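\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Nodal counts of maximal order on arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

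\begin{document}

\begin{abstract}
We prove that every closed arithmetic hyperbolic manifold of dimension $n$ has a finite cover on which a positive proportion of the Laplace eigenfunctions, in a suitable orthonormal basis, have $\asymp\lambda^n$ nodal domains, where $\lambda$ is the frequency. This is the order of Courant's upper bound, and the order predicted by the random wave model. The result holds for all closed arithmetic locally symmetric manifolds of negative curvature. The main tool is an estimate, uniform in the frequency, for the level sets of eigenfunctions that are tamely ramified at a large prime. We also obtain an inverse localisation theorem, and show that any prescribed nodal topology occurs with positive density on a finite cover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Eigenfunctions and nodal domains}

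Zero sets of Laplace eigenfunctions are among the oldest objects of spectral geometry. Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, and let $\psi$ be a real eigenfunction of \emph{frequency} $\lambda>0$, so that $\Delta\psi+\lambda^2\psi=0$. Its \emph{nodal domains} are the connected components of $\{\psi\ne0\}$, and we write $\cN(\psi)$ for their number. Courant's theorem and Weyl's law give
\begin{equation}\label{eq:courant}
\cN(\psi)\ll_M\lambda^n .
\end{equation}

Lower bounds are far more delicate. The round two-sphere has eigenfunctions of arbitrarily large frequency with at most three nodal domains \cite{lewy}, and on generic Kaluza--Klein threefolds almost all eigenfunctions have exactly two \cite{jz2}. In negative curvature, however, Berry's random wave model \cite{berry} suggests that \eqref{eq:courant} is the true order of magnitude. Bogomolny and Schmit \cite{bs} turned this into a precise conjecture in dimension two, and Nazarov and Sodin \cite{ns1,ns2} proved the corresponding statement for the random models in every dimension. Deterministic results of the same order are known on flat tori \cite{bourgain}, and for sums of distorted plane waves on some surfaces of infinite area \cite{ingremeau}.

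For eigenfunctions of closed negatively curved manifolds, the literature is much further from the prediction. It is already hard to show that $\cN(\psi)$ is unbounded, which is a question of Hoffmann-Ostenhof (see \cite{jz1}). Ghosh, Reznikov and Sarnak \cite{grs1,grs2} considered even Hecke--Maass forms on congruence surfaces with a reflection, and proved $\cN(\psi)\gg\lambda^{2/27-\eps}$ under the Lindel\"of hypothesis, with exponent $1/12-\eps$ over $\Q$. Unconditionally, and still for surfaces with a reflection, Jung and Zelditch \cite{jz1} and Jang and Jung \cite{jj} obtained $\cN(\psi)\to\infty$, and Zelditch \cite{zelditch} a logarithmic rate. These proofs count the domains that meet the axis of reflection, and on a hyperbolic surface there are only $O(\lambda)$ of those \cite[Section 1]{grs2}. See also \cite{zenz} for recent quantitative work on Maass forms.

We know of no published example of a closed negatively curved manifold on which the order \eqref{eq:courant} is attained nor, when $n\ge3$, of one on which $\cN(\psi)$ is unbounded. We show here that this order is attained in every dimension, and in every commensurability class of closed arithmetic hyperbolic manifolds.

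\subsection{Main technical results}

An eigenfunction of an arithmetic manifold has Hecke translates, which are eigenfunctions of the same frequency on finite covers. We create nodal domains by superposing a bounded number of them. This requires two things:
\begin{itemize}
\item control of the size of an eigenfunction on a set of positive measure (Theorem \ref{thm:level});
\item control of the local shape of a combination of its translates (Theorem \ref{thm:super}).
\end{itemize}
We describe both informally.

\subsubsection{Level sets of ramified eigenfunctions}

Several waves interfere only at points where their sizes are comparable. A priori, a high frequency eigenfunction could carry its mass on a set of small volume and range over very many orders of magnitude elsewhere. A single term of the superposition would then dominate almost everywhere. A uniform bound in $L^q$ for some $q>2$ would exclude this, but no such bound is available in general.

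Theorem \ref{thm:level} excludes it for the eigenfunctions that transform by a regular character under an Iwahori subgroup at a large prime $p$. Such an eigenfunction belongs to a space of bounded dimension, whose pointwise norm we denote by $b$. For the normalised volume $\mu$, statement (A) gives
\begin{equation}
\mu\{b>t\}\le\theta\quad\Longrightarrow\quad\mu\{b>Ct\}\le\tfrac12\,\mu\{b>t\},
\end{equation}
with $\theta$ and $C$ independent of the frequency. Hence $b$ has a single order of magnitude on a positive proportion of the manifold. We do not determine this order, and we never need to.

The proof treats the eigenfunction as a word in an expander code, in the sense of Tanner \cite{tanner} and of Sipser and Spielman \cite{ss}. A local constraint forces a large value of $b$ at one chamber of the Bruhat--Tits building to persist at a sixth of the adjacent chambers, across every panel. The spectral gap then shows that small level sets expand. The local constraint is an uncertainty principle for the principal series of $\SL_2(\Fp)$. It is of the same kind as Tao's \cite{tao}, and we prove it by reduction modulo $p$, as in Frenkel's proof \cite{frenkel} of Chebotarev's theorem on roots of unity. Non-concentration results from a single Hecke operator go back to Brooks and Lindenstrauss \cite{bl}. A spectral gap alone would not suffice here, since Ramanujan graphs can have eigenvectors supported on a vanishing proportion of the vertices \cite{kk}.

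\subsubsection{Superposition of Hecke translates}

Call \emph{wave} a real solution of $\Delta u+u=0$ on $\R^n$. Once the size is controlled, compactness provides a set of frames of positive measure in which the eigenfunction looks like one and the same function at the scale $1/\lambda$. We have no control over this function, but its average over rotations is a nonzero multiple of the spherical function, and shifted spherical functions approximate any wave. The last device is borrowed from Enciso, Peralta-Salas and Torres de Lizaur \cite{ept}. The equidistribution of Hecke points in the mean \cite{cou} allows us to bring all the required rotated and shifted copies to the same place. This gives Theorem \ref{thm:super}.

\subsection{Consequences}\label{subsec:consequences}

By an \emph{arithmetic manifold of rank one} we mean a closed manifold $\Gamma\backslash X$, where $\Gamma$ is an arithmetic lattice and $X$ is a real, complex or quaternionic hyperbolic space or the octonionic hyperbolic plane. Throughout, $n$ is the real dimension. An \emph{eigenbasis} is an orthonormal basis $(\psi_j)_{j\ge0}$ of real eigenfunctions, with frequencies $\lambda_0\le\lambda_1\le\cdots$.

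\subsubsection{The number of nodal domains}

Our main result is the following.

\begin{thm}[Courant's order]\label{thm:main}
Every arithmetic manifold of rank one and dimension $n$ has a finite cover with an eigenbasis $(\psi_j)$ such that
\begin{equation}
\cN(\psi_j)\asymp\lambda_j^n\asymp j
\end{equation}
for all $j$ in a set of positive lower density.
\end{thm}

\begin{rk}
Every $X$ as above has closed arithmetic quotients \cite{borel}, and the theorem makes no assumption on their type. It applies for instance to all closed arithmetic hyperbolic three-manifolds, including those without totally geodesic surfaces. For quaternionic hyperbolic spaces with $n\ge8$ and for the octonionic plane, all lattices are arithmetic \cite{corlette,gs}, so the theorem covers every closed quotient manifold.
\end{rk}

\begin{rk}
Theorem \ref{thm:main} gives the order of magnitude in the Bogomolny--Schmit prediction, but not an asymptotic formula. It concerns a suitable basis on a suitable cover, and says nothing about the original manifold. The construction uses the multiplicities of the spectrum of the cover, but only bounded ones: each $\psi_j$ is built from a fixed number of translates of one eigenfunction.
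\end{rk}

\subsubsection{Inverse localisation}

On round spheres and on certain flat tori, every wave is a local limit of eigenfunctions \cite{ept,egp}. This property is called \emph{inverse localisation}, and those proofs rely on unbounded multiplicities. We obtain a version in negative curvature, in which the wave appears on a positive proportion of the volume.

\begin{thm}[Inverse localisation]\label{thm:inverse}
Let $M$ be an arithmetic manifold of rank one, $u$ a nonzero wave, $R\ge1$, $k\ge0$ an integer and $\eps>0$. There are a finite cover $M'$ of $M$, an eigenbasis $(\psi_j)$ of $M'$ and $c>0$ such that the following holds for all $j$ in a set of positive lower density. For some $\sigma_j>0$, there are at least $c\lambda_j^n$ disjoint embedded balls $B(x,R/\lambda_j)\subset M'$, each with a linear isometry $\tau_x:\R^n\to T_xM'$, such that
\begin{equation}
\big\|\sigma_j\psi_j\big(\exp_x(\tau_x(\cdot)/\lambda_j)\big)-u\big\|_{C^k(B_R)}\le\eps .
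\end{equation}
Here $B_R$ is the closed ball of radius $R$ about the origin of $\R^n$.
\end{thm}

\subsubsection{Topology of the nodal set}

Canzani and Sarnak \cite{cs} showed that every possible topological type occurs with positive frequency among the nodal components of random waves. The next result is a counterpart for eigenfunctions.

\begin{thm}[Nodal topology]\label{thm:topology}
Let $M$ be an arithmetic manifold of rank one, and $\Sigma\subset\R^n$ a compact connected smooth hypersurface without boundary. Then $M$ has a finite cover with an eigenbasis $(\psi_j)$ such that, for all $j$ in a set of positive lower density, the zero set of $\psi_j$ has $\gg\lambda_j^n$ components diffeomorphic to $\Sigma$.
\end{thm}

\subsection{Structure of the paper}

Section \ref{sec:setting} collects the background on arithmetic manifolds and introduces the eigenfunctions we use. The uncertainty principle and its effect on the building are the subject of Section \ref{sec:uncertainty}. The two technical theorems are proved in Sections \ref{sec:level} and \ref{sec:super}, and Section \ref{sec:consequences} derives the results of Section \ref{subsec:consequences} from them.

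\section{Arithmetic manifolds of rank one}\label{sec:setting}

\subsection{The adelic quotient}

Let $M=\Gamma\backslash X$ be an arithmetic manifold of rank one. Arithmeticity means (see \cite[Chapter IX]{margulis}) that there are a number field $F$, a simply connected absolutely almost simple $F$-group $\bG$, and a surjective homomorphism with compact kernel
\[
G_\infty:=\bG(F\otimes\R)\longrightarrow\operatorname{Isom}(X)^\circ,
\]
such that $\Gamma$ is commensurable with the image of the group of integral points. As $M$ is closed, $\bG$ is anisotropic over $F$. Fix $o\in X$ and let $K_\infty\subset G_\infty$ be its stabiliser. Because $X$ has rank one, $K_\infty$ is transitive on each sphere centred at $o$.

Let $\rho$ be the half-sum of the positive roots in the absolute root system of $\bG$, let $\tilde\alpha$ be the highest root, and put $\ell_0=\langle2\rho,\tilde\alpha^\vee\rangle$. Infinitely many primes split completely in a given finite extension of $F$ that splits $\bG$. We can therefore fix a place $\fp$ of $F$ such that $F_\fp=\Q_p$, the group $\bG$ is split over $F_\fp$, and
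\begin{equation}\label{eq:p}
p^{1/3}>6^{\ell_0},\qquad p-1>\langle\rho,\alpha^\vee\rangle\quad\text{for every root }\alpha .
\end{equation}
Write $G=\bG(F_\fp)$. Fix a compact open subgroup $K^\fp$ of the finite adelic points away from $\fp$, whose projection to some place is torsion-free, and set
\[
Y=\bG(F)\backslash\bG(\A_F)/K^\fp .
\]
This is a compact space. The groups $G_\infty$ and $G$ act on it on the right, the two actions commute, and they preserve the Haar probability measure $\mu$.

For a compact open subgroup $J\subset G$, the group $\Gamma_J=\bG(F)\cap K^\fp J$ is torsion-free, so it acts freely on $X$. By strong approximation \cite[Theorem 7.12]{pr},
\[
M_J:=Y/K_\infty J=\Gamma_J\backslash X .
\]
This closed connected manifold is commensurable with $M$, and $\mu$ projects to its normalised volume. If $\varphi$ is a $K_\infty$-invariant function on $Y$ and $y\in Y$, we define a function $\varphi_y$ on $X$ by $\varphi_y(go)=\varphi(yg)$. It satisfies
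\begin{equation}\label{eq:frame}
\varphi_{yh}(x)=\varphi_y(hx)\qquad(h\in G_\infty,\ x\in X).
\end{equation}

From now on, constants may depend on all the data fixed so far. They never depend on the frequency or on the eigenfunction.

\subsection{Eigenfunctions at the scale of the wavelength}

Identify $T_oX$ isometrically with $\R^n$. For $\lambda\ge1$ and a function $f$ on $X$, put $f^\lambda(z)=f(\exp_o(z/\lambda))$. In the coordinate $z$, the metric of $X$ multiplied by $\lambda^2$ is uniformly smooth and elliptic on each ball, and it tends to the Euclidean metric as $\lambda\to\infty$. If $f$ is an eigenfunction of frequency $\lambda\ge1$, interior elliptic estimates therefore give
\begin{equation}\label{eq:elliptic}
\|f^\lambda\|_{C^k(B_R)}\ll_{k,R}\sup_{B(o,(R+1)/\lambda)}|f| .
\end{equation}
For the same reason, $B(o,R/\lambda)$ can be covered by $O_{R,r}(1)$ balls of radius $r/\lambda$ centred in it. All balls are closed.

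Let $\Phi_\lambda$ be the eigenfunction of frequency $\lambda$ which is radial about $o$ and has $\Phi_\lambda(o)=1$. Its uniqueness gives the mean value formula
\begin{equation}\label{eq:mean}
\int_{K_\infty}f(kx)\,dk=f(o)\Phi_\lambda(x)
\end{equation}
for every eigenfunction $f$ of frequency $\lambda$, where $dk$ is the Haar probability measure.

\begin{lem}\label{lem:shift}
Let $u$ be a wave, $R\ge1$ and $\eps>0$. There are real numbers $\beta_1,\dots,\beta_L$ and $R'\ge R$ with the following property. For all sufficiently large $\lambda$, there are $g_1,\dots,g_L\in G_\infty$ that map $B(o,R/\lambda)$ into $B(o,R'/\lambda)$ and satisfy
\[
\Big|\sum_{l=1}^L\beta_l\Phi_\lambda\big(g_l\exp_o(z/\lambda)\big)-u(z)\Big|\le\eps\qquad(z\in B_R).
\]
\end{lem}

\begin{proof}
Let $\Phi(z)$ be the mean of $e^{iz\cdot\xi}$ over $|\xi|=1$. This is the only radial wave with $\Phi(0)=1$. If a signed measure on $B_R$ annihilates all the translates of $\Phi$, then its Fourier transform vanishes on the unit sphere. It then annihilates $u$, because $u$ is a uniform limit on $B_R$ of combinations of the functions $e^{iz\cdot\xi}$ with $|\xi|=1$ \cite[Section 2]{cs}. By the Hahn--Banach theorem, some finite sum $\sum_l\beta_l\Phi(z-z_l)$ is within $\eps/2$ of $u$ on $B_R$.

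As a function of the radius, $\Phi_\lambda$ satisfies $\Phi_\lambda''+h\Phi_\lambda'+\lambda^2\Phi_\lambda=0$ with a positive function $h$. Thus $(\Phi_\lambda')^2+\lambda^2\Phi_\lambda^2$ is non-increasing, and $|\Phi_\lambda|\le1$. By \eqref{eq:elliptic}, the rescaled functions $(\Phi_\lambda)^\lambda$ are relatively compact in $C^2$ on each ball. Every limit as $\lambda\to\infty$ is a radial wave with value $1$ at the origin, so they converge to $\Phi$.

Choose $g_l$ sending $\exp_o(z_l/\lambda)$ to $o$, and put $R'=R+\max_l|z_l|$. Since $\lambda\,d(\exp_o(z/\lambda),\exp_o(z_l/\lambda))$ tends to $|z-z_l|$, the function $\Phi_\lambda(g_l\exp_o(z/\lambda))$ tends to $\Phi(z-z_l)$, uniformly on $B_R$.
\end{proof}

\subsection{Iwahori subgroups}\label{subsec:iwahori}

We identify $G$ with the $\Q_p$-points of a simply connected Chevalley group, and recall some facts from \cite{im} and \cite[Section 3]{tits}. Let $K$ be the group of $\Z_p$-points, $T$ the split maximal torus and $N$ the normaliser of $T(\Q_p)$ in $G$. Let $I\subset K$ be the standard Iwahori subgroup and $I^+$ its pro-$p$ radical. Then
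\[
I=T(\Z_p)I^+,\qquad I/I^+\simeq T(\Fp),\qquad G=I^+NI^+ .
\]
The group $W=N/T(\Z_p)$ is a Coxeter group. If $w=s_1\cdots s_\ell$ is a reduced expression, and each $g_i$ runs over a set of representatives of the $p$ cosets in $Is_iI/I$, then $g_1\cdots g_\ell$ runs exactly once over $IwI/I$. We set $a=\tilde\alpha^\vee(p)$. The image of $a^m$ in $W$ has length $m\ell_0$.

For a simple reflection $s$, the set $P=I\cup IsI$ is a group whose pro-$p$ radical $P^+$ lies in $I^+$. Let $U\subset\SL_2(\Fp)$ be the upper unipotent subgroup. There are a root $\alpha$ and a homomorphism
\begin{equation}\label{eq:iota}
\iota:\SL_2(\Fp)\to P/P^+,\qquad\iota(U)=I^+/P^+,\qquad\iota(\diag(t,t^{-1}))=\alpha^\vee(t).
\end{equation}
With $e_1,e_2$ the standard basis of $\Fp^2$, the rule $\Fp\,ge_1\mapsto\iota(g)I$ is a bijection from the set of lines in $\Fp^2$ onto $P/I$.

\subsection{The spectral gap}

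The group $G$ acts on functions by $(gf)(y)=f(yg)$. What matters in the following known bound is that the exponent is independent of $p$. The constant may depend on it.

\begin{prop}\label{prop:gap}
There is $C_0>0$ such that, for all $m\ge1$ and all $I^+$-invariant $f_1,f_2\in L^2(Y)$ of mean zero,
\[
|\langle a^mf_1,f_2\rangle|\le\delta_m\|f_1\|\|f_2\|,\qquad\delta_m:=C_0\,p^{-m/3}.
\]
\end{prop}

\begin{proof}
By strong approximation, the only $G$-invariant vectors in $L^2(Y)$ are the constants. The group $G$ is generated by unipotent elements, and the $K$-span of each $f_i$ has dimension at most $[K:I^+]$. Let $\Xi$ be the Harish-Chandra function of $\operatorname{PGL}_2(\Q_p)$. If $G$ has rank at least two, Oh's bound \cite[Theorem 1.1]{oh} for the strongly orthogonal system $\{\tilde\alpha\}$ reads
\[
|\langle a^mf_1,f_2\rangle|\le[K:I^+]\;\Xi\big(\diag(p^{2m},1)\big)\,\|f_1\|\|f_2\|.
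\]
If $G$ has rank one, then $\bG$ is the group of norm one elements of a quaternion algebra. The Jacquet--Langlands correspondence and the Gelbart--Jacquet bound $1/4$ towards the Ramanujan conjecture \cite{gj} give the same estimate, up to a constant, with $\Xi^{1/2}$ in place of $\Xi$; see \cite[Section 3]{gmo}. It remains to recall that $\Xi(\diag(p^{2m},1))\ll mp^{-m}$.
\end{proof}

Let $J$ be $I$ or $I^+$. For a $J$-invariant function $f$, let $\cT^J_mf(y)$ be the average of $f(yg)$ over the finite set $Ja^mJ/J$. Thus $\cT^J_mf$ is the orthogonal projection of $a^mf$ onto the $J$-invariant functions. This operator fixes the constants, so Proposition \ref{prop:gap} gives
\begin{equation}\label{eq:mixing}
\int_Y\big|\cT^J_m\mathbf 1_A-\mu(A)\big|^2d\mu\le\delta_m^2\,\mu(A)
\end{equation}
for every $J$-invariant measurable set $A\subset Y$.

\subsection{Regular constituents}

For $\lambda\ge1$, let $\cE_\lambda\subset L^2(Y)$ be the union, over all compact open $J\subset G$, of the complex eigenspaces of frequency $\lambda$ on $M_J$. It is a smooth admissible representation of $G$ with an invariant inner product, and it is stable under complex conjugation. Every invariant subspace of $\cE_\lambda$ therefore has an invariant orthogonal complement, and is an orthogonal sum of irreducible ones.

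A character $\chi$ of $T(\Fp)=I/I^+$ is \emph{regular} if $\chi\circ\alpha^\vee\ne1$ for every root $\alpha$. Such characters exist: by \eqref{eq:p}, we may compose $\rho$ with a faithful character of $\Fp^\times$. A \emph{regular constituent of frequency $\lambda$} is an irreducible subspace $H\subset\cE_\lambda$ containing a nonzero vector on which $I$ acts by a regular character. We write $H^+$ for its space of $I^+$-invariant vectors.

\begin{lem}\label{lem:constituents}
\leavevmode
\begin{enumerate}
\item There is a constant $d_0$ such that, for every regular constituent $H$, we have $\dim H^+\le d_0$. Moreover $H^+$ has an orthonormal basis of $I$-eigenvectors with regular characters.
\item There is a sequence of regular constituents $H_i$ such that the spaces $H_i+\ol{H_i}$ are pairwise orthogonal, and $\gg\Lambda^n$ of them have frequency at most $\Lambda$, for all large $\Lambda$.
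\end{enumerate}
\end{lem}

\begin{proof}
By Bernstein's theorem \cite{bernstein}, the dimension of the $I^+$-invariants is bounded uniformly over all irreducible admissible representations of $G$. Let $v\in H$ be a nonzero eigenvector with regular character $\chi$, and let $e$ be the average over $I^+$. Since $G=I^+NI^+$, the space $H^+=eH$ is spanned by the vectors $exv$ with $x\in N$. An element $t\in T(\Z_p)$ commutes with $e$, so it multiplies $exv$ by $\chi(x^{-1}tx)$. These characters are conjugates of $\chi$ under the finite Weyl group, hence regular. This proves (1).

For (2), fix a regular $\chi$, and let $m(\lambda)$ be the dimension of the $\chi$-eigenspace of $I$ in $\cE_\lambda$. This is the multiplicity of $\lambda^2$ for the Laplacian on a flat unitary line bundle over $M_I$. Weyl's law thus gives $\sum_{1\le\lambda\le\Lambda}m(\lambda)\asymp\Lambda^n$. It suffices to find $m(\lambda)/(2d_0)$ suitable constituents in each $\cE_\lambda$.

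Suppose that $H_1,\dots,H_r\subset\cE_\lambda$ have been chosen, with $2d_0r<m(\lambda)$, and put $V=\sum_i(H_i+\ol{H_i})$. Some nonzero $\chi$-eigenvector is orthogonal to the $I^+$-invariants of $V$, and hence to $V$. It has a nonzero projection to an irreducible summand $H_{r+1}$ of $V^\perp$, which is therefore regular. As $V=\ol V$, the space $\ol{H_{r+1}}$ is orthogonal to $V$ as well.
\end{proof}

\section{An uncertainty principle}\label{sec:uncertainty}

To a regular constituent $H$, with an orthonormal basis $(v_i)$ of $H^+$, we attach the function
\begin{equation}\label{eq:b}
b(y)=\Big(\sum_i|v_i(y)|^2\Big)^{1/2}=\max\big\{|v(y)|:v\in H^+,\ \|v\|\le1\big\}.
\end{equation}
It is continuous on $Y$ and invariant under $K_\infty$ and $I$. In this section we show that its large values propagate.

\begin{prop}[Propagation]\label{prop:propagation}
There is $\kappa\in(0,1]$ with the following property. For every regular constituent, every $y\in Y$ and every $w\in W$ of length $\ell$, the inequality
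\[
b(yg)\ge\kappa^\ell\,b(y)
\]
holds for a proportion at least $6^{-\ell}$ of the cosets $g\in IwI/I$.
\end{prop}

The constant $\kappa$ depends on $p$, but the proportion does not. This is why the proportion can be played against the spectral gap.

\subsection{The principal series over a finite field}

Let $\eta$ be a nontrivial character of $\Fp^\times$, extended by $\eta(0)=0$. Let $V_\eta$ be the space of functions $f:\Fp^2\setminus\{0\}\to\C$ with $f(tz)=\eta(t)f(z)$ for $t\in\Fp^\times$. The standard intertwining operator $V_\eta\to V_{\ol\eta}$ is given by
\[
f^*(z)=\sum_{\det(z,z')=1}f(z').
\]
Both $|f(z)|$ and $|f^*(z)|$ depend only on the line through $z$.

\begin{lem}\label{lem:uncertainty}
There is $\kappa_0\in(0,1]$, depending only on $p$, such that for all nontrivial $\eta$ and all $f\in V_\eta$ we have
\[
\max\big(|f(z)|,|f^*(z)|\big)\ge\kappa_0\|f\|_\infty
\]
on at least $p/6+1$ of the $p+1$ lines.
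\end{lem}

\begin{proof}
It is enough to prove that, if $f\ne0$, the set $Z$ of lines on which $(f,f^*)\ne(0,0)$ has at least $p/6+1$ elements. Indeed, the $\lceil p/6+1\rceil$-th largest value of $\max(|f|,|f^*|)$ is then a positive continuous function on the compact set $\{\|f\|_\infty=1\}$, and there are finitely many $\eta$.

Let $d\ge2$ be the order of $\eta$. There is an integer $j$ prime to $d$ with $1/6\le j/d\le1/2$. We may take $j=1$ if $d=2$, $j=(d-1)/2$ if $d$ is odd, $j=d/2-1$ if $4\mid d$, and $j=d/2-2$ in the remaining cases. Put $k=j(p-1)/d$, so that
\[
(p-1)/6\le k\le(p-1)/2 .
\]
Let $t_0$ generate $\Fp^\times$. Both $\zeta=\ol\eta(t_0)\in\C$ and $t_0^k\in\Fp$ have order $d$. Hence there is a ring homomorphism $\Z[\zeta]\to\Fp$ with $\zeta\mapsto t_0^k$, and it sends $\ol\eta(t)$ to $t^k$ for every $t\in\Fp$.

Choose a nonzero vector on each line, and identify the lines with these vectors. If $z'\ne z$, the only multiple of $z'$ that occurs in the sum defining $f^*(z)$ is $z'/\det(z,z')$. Therefore
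\[
0=f^*(z)=\sum_{z'\in Z}\ol\eta\big(\det(z,z')\big)f(z')\qquad(z\notin Z).
\]
The columns of the matrix $(\ol\eta(\det(z,z')))_{z\notin Z,\,z'\in Z}$ are thus dependent, so all its minors of size $|Z|$ vanish. The same is true of its image over $\Fp$. We obtain coefficients $c_{z'}\in\Fp$, not all zero, such that the binary form
\[
Q(z)=\sum_{z'\in Z}c_{z'}\det(z,z')^k
\]
vanishes on every line outside $Z$.

Suppose that $|Z|\le k+1$. Then $Q$ has degree $k$ and vanishes on at least $p-k\ge k+1$ lines, so it is the zero polynomial. However, the $k$-th powers of at most $k+1$ pairwise non-proportional linear forms are linearly independent over $\Fp$. This follows from the Vandermonde determinant, since the binomial coefficients $\binom ki$ are prime to $p$. The contradiction shows that $|Z|\ge k+2\ge p/6+1$.
\end{proof}

\subsection{Propagation in the building}

We now prove Proposition \ref{prop:propagation}. By the description of $IwI/I$ in Section \ref{subsec:iwahori} and induction on $\ell$, it suffices to treat a simple reflection $s$. We use the notation of \eqref{eq:iota}.

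By Lemma \ref{lem:constituents}, there is a unit vector $v\in H^+$ with a regular character $\chi$ such that $|v(y)|\ge b(y)/\sqrt{d_0}$. The group $\SL_2(\Fp)$ acts through $\iota$ on the $P^+$-invariant vectors of $H$, and $U$ fixes $v$. The formula
\[
f(ge_1)=v(y\,\iota(g))\qquad(g\in\SL_2(\Fp))
\]
therefore defines a function $f\in V_\eta$, where $\eta=\chi\circ\alpha^\vee\ne1$. It satisfies $\|f\|_\infty\ge b(y)/\sqrt{d_0}$. Now put
\[
v^*=\sum_{u\in U}\iota(u\sigma)v,\qquad\sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
This vector is fixed by $P^+$ and by $\iota(U)$, so it belongs to $H^+$, and $\|v^*\|\le p$. As $u$ runs over $U$, the vector $gu\sigma e_1=gue_2$ runs over all $z'$ with $\det(ge_1,z')=1$. Hence $v^*(y\,\iota(g))=f^*(ge_1)$, and \eqref{eq:b} gives
\[
b(y\,\iota(g))\ge p^{-1}\max\big(|f(ge_1)|,|f^*(ge_1)|\big).
\]
Let $\kappa=\kappa_0/(p\sqrt{d_0})$. By Lemma \ref{lem:uncertainty}, the right-hand side is at least $\kappa\,b(y)$ for at least $p/6+1$ cosets in $P/I$. At least $p/6$ of them lie among the $p$ cosets of $IsI/I$, as required. \qed

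\section{Properties of the level sets}\label{sec:level}

\subsection{Statement of the result}

For a regular constituent of frequency $\lambda$ and $R\ge0$, define
\[
b_R(y)=\max\big\{b(yg):g\in G_\infty,\ d(o,go)\le R/\lambda\big\}.
\]
This is again a continuous function invariant under $K_\infty$ and $I$, and $b_0=b$.

\begin{thm}[Level sets]\label{thm:level}
\leavevmode
\begin{enumerate}
\item[(A)] \textbf{Expansion.} For every $\eps>0$ there are $\theta\in(0,1)$ and $C\ge1$ such that, for all regular constituents, all $R\ge0$ and all $t>0$,
\[
\mu\{b_R>t\}\le\theta\quad\Longrightarrow\quad\mu\{b_R>Ct\}\le\eps\,\mu\{b_R>t\}.
\]
\item[(B)] \textbf{Comparable values.} For every $R\ge1$ there are $C,c>0$ with the following property. For every regular constituent $H$ of frequency $\lambda$, there is a real $I^+$-invariant function $\varphi\in H+\ol H$ such that
\[
\mu\Big\{y:\ \varphi(y)\ge1,\ \sup_{B(o,R/\lambda)}|\varphi_y|\le C\Big\}\ge c .
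\]
\end{enumerate}
\end{thm}

\begin{rk}
Statement (B) gives no upper bound for the $L^2$-norm of $\varphi$. The normalisation is dictated by a quantile of $b_1$, and most of the mass of $\varphi$ may lie outside the set in question.
\end{rk}

\subsection{Expansion}

The actions of $G$ and $G_\infty$ commute. Applying Proposition \ref{prop:propagation} at a point $yg$ where the maximum defining $b_R(y)$ is attained, we see that the proposition also holds for $b_R$, with the same $\kappa$.

By \eqref{eq:p}, we have $6^{m\ell_0}\delta_m\to0$ as $m\to\infty$. Fix $m$ so large that $q=6^{-m\ell_0}$ satisfies $4\delta_m^2\le\eps q^2$, and put
\[
\theta=q/2,\qquad C=\kappa^{-m\ell_0}.
\]
Let $A=\{b_R>t\}$, and suppose that $\mu(A)\le\theta$. If $b_R(y)>Ct$, then $yg\in A$ for a proportion at least $q$ of the cosets $g\in Ia^mI/I$. At every such $y$ we thus have $\cT^I_m\mathbf 1_A(y)-\mu(A)\ge q/2$. By \eqref{eq:mixing},
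\[
\frac{q^2}4\,\mu\{b_R>Ct\}\le\delta_m^2\,\mu(A)\le\frac{\eps q^2}4\,\mu(A).
\]
This proves (A).

\subsection{Comparable values}

Cover $B(o,(R+1)/\lambda)$ by $N_1$ balls $B(g_io,1/\lambda)$, where $g_i\in G_\infty$ and $N_1$ depends only on $R$. Then $b_{R+1}(y)\le\max_ib_1(yg_i)$. Since $\mu$ is invariant, it follows that
\begin{equation}\label{eq:union}
\mu\{b_{R+1}>s\}\le N_1\,\mu\{b_1>s\}\qquad(s>0).
\end{equation}
Let $\theta$ and $C_1$ be the constants of (A) for $\eps=1/(2N_1)$.

A nonzero element of $H^+$ is analytic on the connected manifold $M_{I^+}$, so it does not vanish identically on any ball. Thus $b_1$ is positive on the compact space $Y$, and the number $t=\inf\{s>0:\mu\{b_1>s\}\le\theta\}$ is positive. It satisfies
\[
\mu\{b_1>t\}\le\theta\le\mu\{b_1\ge t\}.
\]
By (A) and \eqref{eq:union}, we have $\mu\{b_{R+1}>C_1t\}\le\theta/2$. The set
\[
A_0=\{b_1\ge t\}\cap\{b_{R+1}\le C_1t\}
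\]
therefore has measure at least $\theta/2$.

It remains to select a real function and to move its large value to the centre. Put $t'=t/(2\sqrt{2d_0})$ and $C=C_1t/t'=2\sqrt{2d_0}\,C_1$. Let $\mathcal F$ consist of the functions $\pm\operatorname{Re}v_i$ and $\pm\operatorname{Im}v_i$, with $v_i$ as in \eqref{eq:b}, so that $|\mathcal F|\le4d_0$. For each $y\in A_0$ there are $\varphi\in\mathcal F$ and $x\in B(o,1/\lambda)$ with
\[
\varphi_y(x)\ge2t',\qquad\sup_{B(o,(R+1)/\lambda)}|\varphi_y|\le Ct'.
\]
By \eqref{eq:elliptic}, there is $r>0$, depending only on $C$, such that $\varphi_y\ge t'$ at all points of $B(o,1/\lambda)$ within $r/\lambda$ of $x$. Cover $B(o,1/\lambda)$ by $N_2=O_r(1)$ balls $B(h_io,r/\lambda)$ centred in it, with $h_i\in G_\infty$ independent of $y$. By \eqref{eq:frame}, for some $i$ we have
\[
\varphi(yh_i)\ge t',\qquad\sup_{B(o,R/\lambda)}|\varphi_{yh_i}|\le Ct'.
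\]
There are at most $4d_0N_2$ pairs $(\varphi,i)$, so one of them satisfies these inequalities on a set of $y$ of measure at least $c=\theta/(8d_0N_2)$. Translating this set by $h_i$ and dividing $\varphi$ by $t'$, we obtain (B). \qed

\section{Properties of the Hecke translates}\label{sec:super}

\subsection{Statement of the result}

\begin{thm}[Superposition]\label{thm:super}
Let $u$ be a wave, $R\ge1$ and $\eps>0$. There are a compact open subgroup $J\subset G$ and $c>0$ with the following property. For every regular constituent $H$ of sufficiently large frequency $\lambda$, there is a real $J$-invariant function $\psi\in H+\ol H$ such that
\[
\mu\Big\{y:\ \sup_{z\in B_R}\big|\psi_y(\exp_o(z/\lambda))-u(z)\big|\le\eps\Big\}\ge c .
\]
\end{thm}

The proof occupies the rest of this section. Apply Lemma \ref{lem:shift} with accuracy $\eps/3$, let $\beta_l$, $R'$ and $g_l$ be as given there, and put
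\[
S=1+\sum_l|\beta_l|,\qquad\eps_1=\frac{\eps}{3S},\qquad\mathcal B=B(o,R'/\lambda).
\]

\subsection{A reference profile}

Apply Theorem \ref{thm:level} (B) with radius $R'+1$. We get a function $\varphi$ and a set $Y_1\subset Y$ of measure $\gg1$. By \eqref{eq:elliptic}, the functions $(\varphi_y)^\lambda$ with $y\in Y_1$ lie in a ball of $C^1(B_{R'})$ that is independent of $H$. By the Arzel\`a--Ascoli theorem, this ball is covered by finitely many closed sets of diameter at most $\eps_1$ in the uniform norm. Hence there is $y_0\in Y_1$ such that, with $f_0=\varphi_{y_0}$, the set
\[
A=\big\{y\in Y:\ |\varphi_y-f_0|\le\eps_1\text{ on }\mathcal B\big\}
\]
has measure at least some $c_1>0$ independent of $H$. The set $A$ is $I^+$-invariant, and $f_0(o)\ge1$.

\subsection{Rotations and shifts}

The group $K_\infty$ acts on the coordinate $z$ by orthogonal transformations, and the Lipschitz constant of $f_0^\lambda$ on $B_{R'}$ is bounded independently of $H$. We may therefore replace the integral in \eqref{eq:mean} by a fixed Riemann sum. That is, there are finitely many $k_r\in K_\infty$ and weights $\nu_r\ge0$ of sum $1$, all independent of $H$, such that
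\[
\Big|\Phi_\lambda(x)-\frac1{f_0(o)}\sum_r\nu_rf_0(k_rx)\Big|\le\eps_1\qquad(x\in\mathcal B).
\]
List the products $k_rg_l$ as $h_1,\dots,h_D$, and the corresponding numbers $\beta_l\nu_r/f_0(o)$ as $\gamma_1,\dots,\gamma_D$. The integer $D$ is independent of $H$, each $h_i$ maps $B(o,R/\lambda)$ into $\mathcal B$, and $\sum_i|\gamma_i|\le S$. Combining the last display with Lemma \ref{lem:shift}, we find
\begin{equation}\label{eq:target}
\Big|\sum_{i=1}^D\gamma_if_0\big(h_i\exp_o(z/\lambda)\big)-u(z)\Big|\le\frac{2\eps}3\qquad(z\in B_R).
\end{equation}

Each term of this sum is realised by $\varphi$ on a set of positive measure. Indeed, $A_i=Ah_i$ is $I^+$-invariant and has measure at least $c_1$, and \eqref{eq:frame} gives
\begin{equation}\label{eq:Ai}
|\varphi_y(x)-f_0(h_ix)|\le\eps_1\qquad\big(y\in A_i,\ x\in B(o,R/\lambda)\big).
\end{equation}

\subsection{Bringing the profiles together}

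Fix $m$ with $2D\delta_m^2\le c_1$, and let $\Omega$ be a set of representatives for $I^+a^mI^+/I^+$. The finite set $\Omega$ and the compact open subgroup
\[
J=\bigcap_{\omega\in\Omega}\omega I^+\omega^{-1}
\]
are independent of $H$. If $y\Omega$ does not meet $A_i$, then $\cT_m^{I^+}\mathbf 1_{A_i}(y)=0$. By \eqref{eq:mixing}, the set of such $y$ has measure at most
\[
\delta_m^2/\mu(A_i)\le1/(2D).
\]
So, for all $y$ in a set of measure at least $1/2$, the set $y\Omega$ meets every $A_i$. By the pigeonhole principle there is a single tuple $(\omega_1,\dots,\omega_D)\in\Omega^D$ for which
\[
Y_2=\{y:\ y\omega_i\in A_i\text{ for }1\le i\le D\}
\]
has measure at least $c=\frac12|\Omega|^{-D}$. Define
\[
\psi(y)=\sum_{i=1}^D\gamma_i\,\varphi(y\omega_i).
\]
This is a real $J$-invariant element of $H+\ol H$. Since $G$ commutes with $G_\infty$, we have $\psi_y=\sum_i\gamma_i\varphi_{y\omega_i}$. For $y\in Y_2$ and $z\in B_R$, the inequalities \eqref{eq:target} and \eqref{eq:Ai} now give
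\[
\big|\psi_y(\exp_o(z/\lambda))-u(z)\big|\le S\eps_1+\frac{2\eps}3=\eps .
\]
This proves Theorem \ref{thm:super}. \qed

\section{Consequences}\label{sec:consequences}

We begin with Theorem \ref{thm:inverse}, which implies the other two.

\subsection{Inverse localisation}

As $u$ is analytic and nonzero, we may assume that $\eps<\sup_{B_R}|u|$. Apply Theorem \ref{thm:super} with radius $R+1$ and accuracy $\eps'\le1$. For $y$ in the set given there, \eqref{eq:elliptic} bounds $(\psi_y)^\lambda-u$ in $C^{k+1}(B_R)$ in terms of $u$, $R$ and $k$ alone. The uniform norm of this function is at most $\eps'$. By interpolation, we can fix $\eps'$ so small that
\begin{equation}\label{eq:Ck}
\|(\psi_y)^\lambda-u\|_{C^k(B_R)}\le\eps .
\end{equation}
In particular $\psi\ne0$.

Regard $\Gamma_J$ as a group of isometries of $X$, and let $M'=(\Gamma\cap\Gamma_J)\backslash X$. This is a finite cover of both $M$ and $M_J$, and it is independent of $H$. We pull $\psi$ back to $M'$. A point $y\in Y$ determines a point $x\in M_J$ and a linear isometry $\R^n\to T_xM_J$, and $(\psi_y)^\lambda$ is the function $\psi$ read in the corresponding rescaled normal coordinates. Let $E\subset M'$ be the set of points above the images of those $y$ that satisfy \eqref{eq:Ck}. Since $\mu$ projects to the normalised volume, $\operatorname{vol}(E)\ge c\operatorname{vol}(M')$.

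Choose a maximal subset of $E$ whose points are at mutual distances greater than $2R/\lambda$. The balls of radius $2R/\lambda$ about these points cover $E$, so there are $\gg\lambda^n$ points. The balls of radius $R/\lambda$ about them are disjoint, and they are embedded when $\lambda$ is large. Thus $\psi$ has the property required in Theorem \ref{thm:inverse}.

Finally, let $H$ run over the constituents of large frequency in Lemma \ref{lem:constituents} (2). The resulting eigenfunctions of $M'$ are pairwise orthogonal, and $\gg\Lambda^n$ of them have frequency at most $\Lambda$. Normalise them, letting $\sigma_j$ be the original norms, and complete them to an eigenbasis. By Weyl's law on $M'$, their indices have positive lower density. \qed

\subsection{The number of nodal domains}

To prove Theorem \ref{thm:main}, take for $u$ the radial wave $\Phi$. It is a positive multiple of the Bessel function $|z|^{1-n/2}J_{n/2-1}(|z|)$, so there is $R\ge1$ such that $\Phi$ takes a negative value $-\gamma$ on the sphere $|z|=R$. Apply Theorem \ref{thm:inverse} with $k=0$ and $\eps<\min(1,\gamma)$. On each of the balls obtained, $\psi_j$ is positive at the centre and negative on the boundary. The nodal domain of the centre is therefore contained in the ball, and $\cN(\psi_j)\ge c\lambda_j^n$. The upper bound is \eqref{eq:courant}, and $\lambda_j^n\asymp j$ by Weyl's law. \qed

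\subsection{Topology of the nodal set}

By \cite[Theorem 1]{cs} and its proof in \cite[Section 3]{cs}, there is a wave $u$ whose zero set has a compact component $\Sigma'$, diffeomorphic to $\Sigma$, on which $\nabla u$ does not vanish. Take a thin tubular neighbourhood of $\Sigma'$, contained in some ball $B_R$, on which the derivative of $u$ along the normal segments is bounded away from zero. If $f$ is close enough to $u$ in $C^1(B_R)$, then $f$ has exactly one zero on each normal segment, and this zero is simple and interior. The zeros of $f$ in the neighbourhood thus form a component of its zero set diffeomorphic to $\Sigma$. Theorem \ref{thm:topology} now follows from Theorem \ref{thm:inverse} with $k=1$. \qed

\end{document}
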